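\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\title[The Fermi edge singularity]{Variable potentials and the Fermi edge singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\h}{\mathfrak h}
\newcommand{\HH}{\mathcal H}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\les}{\lesssim}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\,d}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator*{\slim}{s-lim}

\begin{document}
\maketitle

\section{Introduction}
Take the Schr\"odinger equation on $\R^d$, $1\le d\le 3$,
\be\label{schr}
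i\partial_t\psi=H_0\psi+V(t,x)\psi,\qquad H_0=-\Delta,
\ee
with a real potential that acts only during a bounded interval $[t_-,t_+]$, and let it drive every particle of an ideal Fermi gas. The gas starts in its ground state: the filled states form the range of $P=\one_{(-\infty,\mu)}(H_0)$, where $\mu>0$ is the Fermi energy. If $U(t,s)$ is the propagator of \eqref{schr}, the transitions across the Fermi level are described by
\be\label{B}
B=(1-P)\,e^{it_+H_0}U(t_+,t_-)e^{-it_-H_0}\,P .
\ee
For the potentials considered here $B$ is of trace class. The number of particles finally found above the Fermi level has generating function $\det(1+(z-1)B^*B)$. The probability that the gas is back in its ground state is
$$
\D(B):=\det(1-B^*B).
$$
In a finite system this is the squared overlap of two Slater determinants. In infinite volume we take these standard formulas as definitions.

The gas has excitations of arbitrarily small energy, and this leads to two laws that have been used in physics since about 1970. Both involve only the scattering matrix at energy $\mu$, whose eigenvalues we write as $e^{2i\delta_j}$. If a fixed potential is switched on for a long time $T$, one expects
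\be\label{edge}
\D(B)\sim c\,T^{-2\gamma},\quad \gamma=\frac1{\pi^2}\sum_j\delta_j^2\quad\text{(Fermi edge singularity)}.
\ee
If instead the potential is $V(\eps t,x)$ with $\eps\to0$, the adiabatic theorem is expected to fail. For radial potentials the prediction is
\be\label{slow}
\D(B)\to\exp\Big(-\frac1{2\pi^2}\sum_j\iint\frac{(\delta_j(s)-\delta_j(s'))^2}{(s-s')^2}\dd s\dd s'\Big)\quad\text{(slow cycle)}.
\ee

We derive \eqref{edge}, and a form of \eqref{slow} that needs no symmetry, from equation \eqref{schr}. The potentials need not be small, radial or of finite rank.

\section{Main result}
Let $w(x)=\langle x\rangle^{-6}$, and let $X$ be the space of real potentials with $\|V\|_X:=\|w^{-2}V\|_{L^\infty}<\infty$. For $V\in X$, let $S(V)$ be the scattering matrix of $H_0+V$ at energy $\mu$. It is unitary on $\h=L^2(\mathbb S^{d-1})$, and $S(V)-1$ is of trace class.

\begin{theorem}\label{main}
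Let $V\in X$, $H=H_0+V$, $Q=\one_{(-\infty,\mu)}(H)$ and $B_T=(1-P)e^{-iTH}P$. Suppose that\\
i) $-1$ is not an eigenvalue of $S(V)$.\\
Write the eigenvalues of $S(V)$, with multiplicity, as $e^{2i\delta_j}$ with $|\delta_j|<\pi/2$, and put $\gamma=\pi^{-2}\sum_j\delta_j^2$. Then $\D(B_T)\les T^{-2\gamma}$ for $T\ge1$. Suppose also that\\
ii) $\Ran P\cap\ker Q=\ker P\cap\Ran Q=\{0\}$.\\
Then
$$
\lim_{T\to\infty}T^{2\gamma}\,\D(B_T)\quad\text{exists and belongs to }(0,\infty).
$$
If ii) fails and $H$ has no eigenvalues, this limit is zero.
\end{theorem}

We deduce this from a statement about variable potentials. Set
$$
(F(E)\psi)(\omega)=2^{-1/2}E^{(d-2)/4}\widehat\psi(\sqrt E\,\omega),\qquad \omega\in\mathbb S^{d-1}.
$$
This identifies $L^2(\R^d)$ with $L^2((0,\infty);\h)$, and $H_0$ with multiplication by $E$. We regard that space as a subspace of $\HH=L^2(\R;\h)$ and extend operators by zero. A bounded function $\Sigma:\R\to\mathcal B(\h)$ acts on $g\in\HH$ by multiplying its Fourier transform $\int e^{-itE}g(E)\dd E$ by $\Sigma(t)$. With $\Pi$ the multiplication by $\one_{E<\mu}$, define the Hankel operator
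$$
\Gamma[\Sigma]=(1-\Pi)\,\Sigma\,\Pi .
$$
The trace and Hilbert--Schmidt norms are denoted by $\|\cdot\|_1$ and $\|\cdot\|_2$.

\begin{theorem}\label{adiab}
Let $s\mapsto V(s)\in X$ be a compactly supported $C^3$ curve such that\\
i) its values lie in a compact set $\mathcal K\subset X$;\\
ii) $\sum_{j=1}^3\int\|\partial_s^jV(s)\|_X\dd s\le L$.\\
For $0<\eps\le1$, let $B^\eps$ be the operator \eqref{B} for the potential $V(\eps t)$. Then
$$
\big\|B^\eps-\Gamma[S(V(\eps\,\cdot))]\big\|_1\le C\eps,
$$
where $C$ depends only on $\mu$, $\mathcal K$ and $L$.
\end{theorem}

\begin{corollary}\label{cor}
In Theorem \ref{adiab}, put $\Gamma=\Gamma[S(V(\cdot))]$. For every $z\in\mathbb C$,
$$
\det\big(1+(z-1)B^{\eps*}B^\eps\big)=\det\big(1+(z-1)\Gamma^*\Gamma\big)+O(\eps).
$$
In particular $\D(B^\eps)\to\D(\Gamma)$, and $\D(\Gamma)=1$ only if $S(V(s))=1$ for all $s$. If the $V(s)$ are radial, \eqref{slow} holds, with phase shifts that are continuous in $s$ and vanish for large $|s|$.
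\end{corollary}

Remarks:

1) Both hypotheses of Theorem \ref{main} hold when $\|V\|_X$ is small. They also hold for any $V$ of one sign such that no phase shift of $\lambda V$ reaches $\pm\pi/2$ as $\lambda$ goes from $0$ to $1$. This is proved in Section \ref{hyp}.

2) Nothing is assumed at zero energy. In Theorem \ref{adiab}, bound states may appear and disappear in any manner during the cycle.

3) The constant in Theorem \ref{adiab} does not depend on how long the potential rests between two changes. This uniformity is what gives Theorem \ref{main}.

4) The phase shifts in Theorem \ref{main} are principal values. Those in \eqref{slow} are followed by continuity and can be arbitrarily large.

5) We do not treat a sudden switch when a phase shift equals $\pi/2$, and we do not find the exact rate when ii) fails. The static overlap in a large box is also a separate question. The decay assumed on $V$ has not been optimized.

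\section{History of the problem}
There are two lines of work, one on the time evolution of the gas and one on the overlap of ground states.

Anderson \cite[1967]{and} observed that a local potential makes the ground state of a large Fermi gas nearly orthogonal to the unperturbed one. Nozi\`eres--De~Dominicis \cite[1969]{nd} found \eqref{edge} in their theory of X-ray spectra of metals. They used a separable potential and replaced the Green function by its long-time form. Combescot--Nozi\`eres \cite[1971]{cn} explained the role of bound states.

Variable potentials were studied by M\"uller-Hartmann--Ramakrishnan--Toulouse \cite[1971]{mrt} and Blandin--Nourtier--Hone \cite[1976]{bnh}, to whom \eqref{slow} goes back. For several channels, d'Ambrumenil--Muzykantskii \cite[2005]{am} express the response through a matrix Riemann--Hilbert problem for the frozen scattering matrix. Thus the operator $\Gamma[S]$ in Theorem \ref{adiab} is the physicists' answer. These derivations do not estimate the error made in passing to it.

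Rigorous work has mostly concerned Anderson's static overlap. K\"uttler--Otte--Spitzer \cite[2014]{kos} treated one dimension. Gebert--K\"uttler--M\"uller \cite[2014]{gkm} proved an upper bound in all dimensions. With Otte \cite[2016]{gkmo} they improved its exponent to the number $\gamma$ of Theorem \ref{main}, with a loss $o(1)$. Gebert \cite[2015]{geb} found the exact exponent for a point interaction. The relevant spectral theory of $P-Q$ is due to Pushnitski--Yafaev \cite[2010]{py} and Frank--Pushnitski \cite[2015]{fp}.

For slowly driven gases, Avron--Elgart--Graf--Sadun--Schnee \cite[2004]{aegss} proved that the frozen scattering matrix gives the mean pumped current. Cornean--Duclos--Purice \cite[2012]{cdp} computed the strong adiabatic limit of the one-particle density matrix in a model with leads. Such limits do not determine $\D(B)$, which depends on a layer of width $\eps$ around the Fermi energy. We know of no earlier proof of \eqref{edge} or \eqref{slow} for Schr\"odinger operators with general local potentials.

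Our method comes from a different subject. To obtain Strichartz estimates for large variable potentials, Beceanu \cite[2013]{bec} conjugates the equation by the wave operators of the instantaneous Hamiltonian and estimates their time derivative.

\section{Proof}
\subsection{Idea of the proof}
Let $W_\pm(t)$ be the wave operators of $H_t=H_0+V_t$, with $t$ frozen. Since $H_tW_\pm(t)=W_\pm(t)H_0$, the function $W_\pm(t)e^{-itH_0}g$ solves \eqref{schr} up to an error containing $\dot W_\pm$. As in \cite{bec}, the gain is that $\dot W_\pm$ carries the localized factor $\dot V$.

We use this twice. With $W_-$ the error is not small, since it is the source of the excitations. It consists of waves emitted from the region where the potential varies. We follow these waves with $W_+$, whose error is small on them. What remains is the product $W_+^*\dot VW_-$, and at the Fermi energy this is the derivative of the scattering matrix. States deep in the Fermi sea need a separate argument, which avoids wave operators at zero energy.

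A sudden switch differs from a slow one by two fixed unitary operators that commute with $P$ modulo the trace class. This reduces Theorem \ref{main} to a Hankel operator whose determinant is explicit.

\subsection{The wave operators}
We use the following standard facts; see \cite{agm,yaf}. For $V\in X$ and $H=H_0+V$, the operators
$$
W_\pm(V)=\slim_{t\to\pm\infty}e^{itH}e^{-itH_0}
$$
exist and are complete. The operator $H$ has no singular continuous spectrum and no positive eigenvalues, and its eigenvectors span a space of finite dimension. For $E>0$ the operators $\mathcal R_\pm(E)=w(H_0-(E\pm i0))^{-1}w$ are $C^4$ in norm, and $1+\mathcal R_\pm(E)v$ is invertible, where $v=w^{-2}V$. Put
$$
G_0(E)=wF(E)^*,\qquad G_\pm(V,E)=(1+\mathcal R_\mp(E)v)^{-1}G_0(E).
$$
Then, for $g$ compactly supported in $(0,\infty)$,
\be\label{stat}
wW_\pm g=\int G_\pm(E)g(E)\dd E,\qquad S(V)=1-2\pi i\,G_0(\mu)^*vG_-(\mu).
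\ee

The kernel of $G_0(E)$ is a multiple of $w(x)e^{i\sqrt E x\cdot\omega}$, and $|x|^4w\in L^2$. So $G_0$ is $C^4$ in the Hilbert--Schmidt norm. Hence $G_\pm$ is smooth in $V$ and $C^4$ in $E$ in that norm, with derivatives bounded on compact subsets of $X\times(0,\infty)$. Differentiating \eqref{stat} along a curve $V_t$ gives
\be\label{dS}
\partial_tS(V_t)=-2\pi i\,G_+(\mu)^*\,\dot v\,G_-(\mu).
\ee
For $\chi\in C_c^\infty(0,\infty)$ and $V,V'\in\mathcal K$, four integrations by parts in $E$ give
\be\label{decay}
\big\|wW_+(V')e^{-i\tau H_0}\chi(H_0)W_+(V)^*w\big\|_1\les\langle\tau\rangle^{-4}.
\ee
In the same way, $\|wW_\pm e^{-i\tau H_0}g\|\les_g\langle\tau\rangle^{-4}$ for $g\in C_c^4((0,\infty);\h)$.

\begin{lemma}\label{conj}
Let $V_t$ be a $C^1$ curve in $X$, $W_\pm(t)=W_\pm(V_t)$ and $g\in C^4_c((0,\infty);\h)$. Then $W_\pm(t)g$ is $C^1$ and
\be\label{dW}
\dot W_\pm(t)g=\pm i\int_0^\infty e^{\pm i\tau H_t}\,\dot V_t\,W_\pm(t)e^{\mp i\tau H_0}g\dd\tau .
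\ee
Moreover,
\begin{multline}\label{duh}
U(t_2,t_1)W_\pm(t_1)e^{-it_1H_0}g\\
=W_\pm(t_2)e^{-it_2H_0}g-\int_{t_1}^{t_2}U(t_2,t)\dot W_\pm(t)e^{-itH_0}g\dd t .
\end{multline}
\end{lemma}
\begin{proof}
The vector $e^{\pm i\tau H_{t'}}W_\pm(t)e^{\mp i\tau H_0}g$ tends to $W_\pm(t')g$ as $\tau\to\infty$. Integrating its derivative in $\tau$,
$$
W_\pm(t')g-W_\pm(t)g=\pm i\int_0^\infty e^{\pm i\tau H_{t'}}(V_{t'}-V_t)W_\pm(t)e^{\mp i\tau H_0}g\dd\tau .
$$
The decay just noted and dominated convergence give \eqref{dW} and its continuity in $t$. For \eqref{duh}, differentiate $U(t_2,t)W_\pm(t)e^{-itH_0}g$ and use the intertwining property.
\end{proof}

In the next lemma and in Section \ref{slowsec}, $V_t=V(\eps t)$ is as in Theorem \ref{adiab}, dots are $t$-derivatives, and constants depend only on $\mu,\mathcal K,L$ and fixed cutoffs. We have
\be\label{sizes}
\|\dot V_t\|_X\les\eps,\quad\int\|\dot V_t\|_X\dd t\les1,\quad\int\big(\|\ddot V_t\|_X+\|\dot V_t\|_X^2\big)\dd t\les\eps .
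\ee
Write $\U_t=e^{it_+H_0}U(t_+,t)$, and note that $W_+(t_\pm)=W_-(t_\pm)=1$.

\begin{lemma}\label{out}
For $\chi\in C_c^\infty(0,\infty)$, $t\le t_+$ and $\sigma\ge0$,
$$
\big\|\U_t\,e^{-i\sigma H_t}\chi(H_t)w-e^{i(t-\sigma)H_0}\chi(H_0)W_+(t)^*w\big\|_1\les\eps\langle\sigma\rangle^{-2}.
$$
\end{lemma}
\begin{proof}
We have $\chi(H_t)=W_+(t)\chi(H_0)W_+(t)^*$. Apply \eqref{duh} on $[t,t_+]$ to $g=e^{i(t-\sigma)H_0}\chi(H_0)W_+(t)^*w\phi$, where $\phi\in L^2$. This $g$ is in $C_c^4$ by \eqref{stat}. The difference to be estimated equals
$$
-\int_t^{t_+}\U_{t'}\,\dot W_+(t')\,e^{-i(t'-t+\sigma)H_0}\chi(H_0)W_+(t)^*w\dd t'.
$$
By \eqref{dW}, \eqref{decay} and \eqref{sizes}, its trace norm is at most
$$
C\eps\int_t^\infty\!\!\int_0^\infty\langle\tau+t'-t+\sigma\rangle^{-4}\dd\tau\dd t'\les\eps\langle\sigma\rangle^{-2}.\qedhere
$$
\end{proof}

\subsection{Traces and determinants}
The operator $w^2P$ is of trace class \cite[Theorem 4.5]{sim}. Differentiating $U(t_2,t)PU(t,t_1)$, we get for any bounded piecewise continuous $V_t\in X$ that
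\be\label{comm}
\|[U(t_2,t_1),P]\|_1\les\int_{t_1}^{t_2}\|V_t\|_X\dd t .
\ee
In particular $B$ is of trace class.

\begin{lemma}\label{kernel}
a) Let $a(E):\h\to L^2$ be $C^2$ in trace norm and supported in a bounded interval $I$. Then $g\mapsto\int a(E)g(E)\dd E$ has trace norm at most $C_I\|a\|_{C^2}$.

b) Let $n_t(E',E)$, $E'>E$, be trace class operators on $\h$, compactly supported in $t$. Suppose that the derivatives below are continuous and
$$
(E'-E)^{a+b}\|\partial_t^j\partial_{E'}^a\partial_E^b\,n_t\|_1\le m_j(t),\qquad j=0,2,\quad 0\le a,b\le2,
$$
whenever $|E'-\mu|+|E-\mu|\le16(E'-E)$. Then the operator with kernel
$$
\one_{E<\mu<E'}\int e^{i(E'-E)t}n_t(E',E)\dd t
$$
has trace norm $\les(\|m_0\|_{L^1}\|m_2\|_{L^1})^{1/2}$.
\end{lemma}
\begin{proof}
For a), expand $a$ in a Fourier series on $I$. The coefficients are summable in trace norm, and each term gives an operator of trace norm $|I|^{1/2}$ times that of its coefficient.

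For b), use a smooth dyadic partition of unity in $E'-E$, with pieces supported in $[h/2,2h]$. On such a piece we may insert smooth cutoffs to $|E-\mu|,|E'-\mu|<4h$ without changing the kernel. A double Fourier series on this square shows that the cut-off $n_t$ defines an operator of trace norm $\les h\,m_0(t)$. The factors $e^{iE't}$ and $e^{-iEt}$ are unitary, so the piece contributes $\les h\|m_0\|_{L^1}$. Integrating twice by parts in $t$ gives also the bound $h^{-1}\|m_2\|_{L^1}$. Sum the smaller of the two over $h\in2^{\mathbb Z}$.
\end{proof}

If $\Sigma-\Sigma_0$ is compactly supported for a constant $\Sigma_0$, then $\Gamma[\Sigma]$ has kernel
\be\label{hankel}
\frac1{2\pi}\int e^{i(E'-E)t}(\Sigma(t)-\Sigma_0)\dd t,\qquad E<\mu<E'.
\ee
So $\Gamma[\Sigma]$ is of trace class if $\Sigma-\Sigma_0$ is $C^2$ in trace norm.

For real $\varphi\in C_c^3(\R)$ and scalar-valued functions,
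\be\label{szego}
\D(\Gamma[e^{i\varphi}])=\exp\Big(-\frac1{8\pi^2}\iint\frac{(\varphi(t)-\varphi(t'))^2}{(t-t')^2}\dd t\dd t'\Big).
\ee
This is the Szeg\H o--Widom identity \cite{wid} for Toeplitz operators, $\det T(e^{-i\varphi})T(e^{i\varphi})=\exp(-\sum_{k\ge1}k|\varphi_k|^2)$, moved from the circle to the line by the Cayley transform.

For an operator $\Lambda$ put $\widehat\Lambda=\left(\begin{smallmatrix}0&\Lambda^*\\ \Lambda&0\end{smallmatrix}\right)$. If $\Lambda$ is of trace class, $\D(\Lambda)=\det(1+\widehat\Lambda)$.

\begin{lemma}\label{det}
Let $\Lambda,\Lambda'$ be of trace class, $\|\Lambda\|\le c<1$ and $\eta=2\|\Lambda'-\Lambda\|_1/(1-c)$. Then $|\D(\Lambda')/\D(\Lambda)-1|\le e^\eta-1$. If $\|\Lambda'\|\le1$, also
$$
\D(\Lambda')\le\frac{1-\|\Lambda'\|}{1-c}\,e^\eta\,\D(\Lambda).
$$
\end{lemma}
\begin{proof}
The ratio is $\det(1+Z)$, where
$$
Z=(1+\widehat\Lambda)^{-1/2}(\widehat{\Lambda'}-\widehat\Lambda)(1+\widehat\Lambda)^{-1/2},\qquad\|Z\|_1\le\eta .
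$$
This gives the first claim. If $\|\Lambda'\|\le1$, then $1+Z\ge0$, and the bottom of its spectrum is at most $(1-\|\Lambda'\|)/(1-c)$. The remaining eigenvalues have product at most $e^\eta$.
\end{proof}

\subsection{Slow potentials}\label{slowsec}
We prove Theorem \ref{adiab}. Choose $f\in C_c^\infty(\R)$ that vanishes on $[2\mu/3,\infty)$ and equals $1$ on $[-E_0,\mu/3]$, where $-E_0$ lies below the spectra of all the $H_t$. Choose $\chi\in C_c^\infty(0,\infty)$ equal to $1-f$ on $(0,\mu]$, and $\tilde\chi\in C_c^\infty(0,\infty)$ equal to $1$ near the support of $\chi$. Then
$$
B^\eps=B^\eps f(H_0)+B^\eps\chi(H_0).
$$
The first term is $O(\eps)$ in trace norm by the next lemma, with $t_0=t_-$. The commutator argument in its proof is of a kind used in \cite{aegss}.

\begin{lemma}\label{deep}
If $t_0\le t_+$ and $\dot V_{t_0}=0$, then $\|(1-P)\U_{t_0}f(H_{t_0})\|_1\les\eps$.
\end{lemma}
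\begin{proof}
Let $R=(H_t-z)^{-1}$. The Helffer--Sj\"ostrand formula \cite{dav} reads $f(H_t)=\int R\dd\nu(z)$, where $\nu$ has a compactly supported density that vanishes to any prescribed order on $\R$. Put $A_t=\int R^2\dot V_tR\dd\nu$. Then
$$
[H_t,A_t]=\int(R\dot V_tR-R^2\dot V_t)\dd\nu=-\partial_tf(H_t)+f'(H_t)\dot V_t,
$$
and therefore
$$
\frac d{dt}\,\U_t\big(f(H_t)-iA_t\big)U(t,t_0)=\U_t\big(f'(H_t)\dot V_t-i\dot A_t\big)U(t,t_0).
$$
Integrate over $[t_0,t_+]$ and apply $1-P$. As $A_{t_0}=A_{t_+}=0$ and $(1-P)f(H_0)=0$, the left side gives $-(1-P)\U_{t_0}f(H_{t_0})$.

Since $d\le3$, $\|wR\|_2\les|\operatorname{Im}z|^{-1}$ on the support of $\nu$. Each term of $\dot A_t$ contains a factor $R\dot V_tR$ or $R\ddot V_tR$, so $\|\dot A_t\|_1\les\|\ddot V_t\|_X+\|\dot V_t\|_X^2$.

On the spectrum of $H_t$, $f'$ agrees with a function in $C_c^\infty(0,\mu)$. Lemma \ref{out} with $\sigma=0$ then gives $\|(1-P)\U_tf'(H_t)w\|_1\les\eps$. We conclude by \eqref{sizes}.
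\end{proof}

Now let $g\in C_c^\infty((0,\mu);\h)$; such functions are dense in $\Ran P$. Apply \eqref{duh} with $W_-$ on $[t_-,t_+]$. The boundary term is killed by $1-P$, and \eqref{dW} gives the absolutely convergent integral
\be\label{window}
B^\eps\chi g=i\int\!\!\int_0^\infty(1-P)\,\U_t\,e^{-i\sigma H_t}\,\dot V_t\,W_-(t)e^{-i(t-\sigma)H_0}\chi g\dd\sigma\dd t .
\ee
Insert $1=(1-\tilde\chi(H_t))+\tilde\chi(H_t)$ in front of $\dot V_t$.

\emph{The part with $1-\tilde\chi$.} We integrate in $\sigma$, using a factor $e^{-\kappa\sigma}$ and letting $\kappa\downarrow0$. This part becomes $\int(1-P)\U_tZ^{(1)}_te^{-itH_0}g\dd t$, where
$$
Z_t^{(k)}g=\int\frac{1-\tilde\chi(H_t)}{(H_t-E)^k}\,w\,\dot v_t\,G_-(V_t,E)\chi(E)g(E)\dd E .
$$
We have $H_tZ_t^{(2)}-Z_t^{(2)}H_0=Z_t^{(1)}$, and $Z^{(2)}_{t_\pm}=0$. Differentiating $\U_tZ_t^{(2)}e^{-itH_0}$ shows that this part equals $i\int(1-P)\U_t\dot Z_t^{(2)}e^{-itH_0}g\dd t$.

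To estimate it, write
$$
(1-\tilde\chi(H_t))(H_t-E)^{-2}w=\phi_E(H_t)\,(H_t+E_0+1)^{-1}w .
$$
The function $\phi_E$ and its $E$-derivatives are bounded in $H^2(\R)$ for $E$ in the support of $\chi$. By Fourier inversion, $\phi_E(H_t)$ is bounded and its $t$-derivative is $O(\|\dot V_t\|_X)$, and the same holds for its $E$-derivatives. The factor $(H_t+E_0+1)^{-1}w$ and its $t$-derivative obey the same bounds in Hilbert--Schmidt norm, as does $G_-$. Lemma \ref{kernel} a) gives
$$
\|\dot Z_t^{(2)}\|_1\les\|\ddot V_t\|_X+\|\dot V_t\|_X^2 .
$$
By \eqref{sizes}, this part of \eqref{window} is $O(\eps)$ in trace norm.

\emph{The part with $\tilde\chi$.} By Lemma \ref{out} we may replace $\U_te^{-i\sigma H_t}\tilde\chi(H_t)w$ by $e^{i(t-\sigma)H_0}\tilde\chi(H_0)W_+(t)^*w$. The error has trace norm at most
$$
C\int\|\dot V_t\|_X\dd t\int_0^\infty\eps\langle\sigma\rangle^{-2}\dd\sigma\les\eps .
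$$
Integrating in $\sigma$ as before, we are left with the kernel
\be\label{mainker}
\frac1{E'-E}\int e^{i(E'-E)t}M_t(E',E)\dd t,\qquad E<\mu<E',
\ee
where
$$
M_t(E',E)=\tilde\chi(E')\,G_+(V_t,E')^*\,\dot v_t\,G_-(V_t,E)\,\chi(E),
$$
extended by zero to $\R^2$.

By \eqref{dS}, $M_t(\mu,\mu)=\frac i{2\pi}\partial_tS(V_t)$. If we put this in place of $M_t(E',E)$ in \eqref{mainker} and integrate by parts, we obtain the kernel \eqref{hankel} of $\Gamma[S(V_\cdot)]$. The difference is covered by Lemma \ref{kernel} b), with
$$
n_t=\frac{M_t(E',E)-M_t(\mu,\mu)}{E'-E}.
$$
Indeed, $M_t$ has fixed compact support and bounded derivatives in $(E',E)$. In the region of that lemma the numerator is therefore $O(E'-E)$, and its derivatives in the energies vanish for large $E'-E$. So we may take
$$
m_0=C\|\dot V_t\|_X,\qquad m_2=C\big(\|\partial_t^3V_t\|_X+\|\ddot V_t\|_X\|\dot V_t\|_X+\|\dot V_t\|_X^3\big).
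$$
Then $\|m_0\|_{L^1}\les1$ and $\|m_2\|_{L^1}\les\eps^2$, so the difference is $O(\eps)$ in trace norm. Theorem \ref{adiab} is proved.

\begin{proof}[Proof of Corollary \ref{cor}]
A dilation of $E-\mu$ shows that $\Gamma[\Sigma(\eps\,\cdot)]$ is unitarily equivalent to $\Gamma[\Sigma]$. The first claim follows, since determinants are Lipschitz on bounded sets of trace class operators.

If $\D(\Gamma)=1$, then $\Gamma=0$. By \eqref{hankel}, the Fourier transform of the compactly supported function $S(V(s))-1$ then vanishes on a half-line, hence everywhere.

For radial potentials $S(V)$ is diagonal in spherical harmonics. The space of these potentials is simply connected, so each $\delta_j$ is a smooth function on it with $\delta_j(0)=0$. Apply \eqref{szego} with $\varphi=2\delta_j(V(\cdot))$ and multiply over $j$.
\end{proof}

\subsection{The sudden switch}
We prove Theorem \ref{main}. Let $N$ be the projection onto the eigenvectors of $H$. It has finite rank, and $N\le Q$. By completeness of the wave operators,
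\be\label{asym}
\lim_{T\to\pm\infty}\|Pe^{-iTH}\xi\|=\|Q\xi\|\qquad\text{if }N\xi=0 .
\ee
Let $e_T$ be multiplication by $e^{iTE}$ on $\HH$.

\emph{The comparison operator.} Fix a smooth $\rho:\R\to[0,1]$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. For $0<\eps\le1$ put
$$
\rho_T(t)=\rho(\eps t)\,\rho(\eps(T-t)).
$$
Write $S(V)=e^{2i\Theta}$, where $\Theta$ is the trace class operator with eigenvalues $\delta_j$, and set $\Gamma_T=\Gamma[e^{2i\rho_T\Theta}]$.

Subtracting the constant $e^{i\Theta}\cos\Theta$ from the symbol does not change $\Gamma_T$. Since $|e^{2i\lambda\delta}-e^{i\delta}\cos\delta|\le|\sin\delta|$ for $0\le\lambda\le1$ and $|\delta|<\pi/2$,
\be\label{norm}
\|\Gamma_T\|\le c_*:=\max_j|\sin\delta_j|<1 .
\ee
By \eqref{szego},
$$
\log\D(\Gamma_T)=-\frac\gamma2\iint\frac{(\rho_T(t)-\rho_T(t'))^2}{(t-t')^2}\dd t\dd t' .
$$
The region where one variable is in $[0,T]$ and the other is outside $[-1/\eps,T+1/\eps]$ contributes $4\log(1+\eps T)$ to the integral. In the rest of the support of the integrand, one variable lies on a ramp, and this part converges as $T\to\infty$. Thus, for fixed $\eps$,
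\be\label{model}
T^{2\gamma}\D(\Gamma_T)\text{ has a limit in }(0,\infty).
\ee

\emph{A decomposition.} The potential $\rho_T(t)V$ satisfies the hypotheses of Theorem \ref{adiab}, with $\mathcal K$ and $L$ independent of $T$ and $\eps$. For it,
$$
B^\eps=e_T(1-P)U_2\,e^{-iTH}\,U_1P,
$$
where
$$
U_1=U(0,-1/\eps)e^{iH_0/\eps},\qquad U_2=e^{iH_0/\eps}U(T+1/\eps,T).
$$
The operators $U_1,U_2$ do not depend on $T$, and $[U_j,P]$ is of trace class by \eqref{comm}. Also,
$$
S(\rho_T(t)V)-e^{2i\rho_T(t)\Theta}=D_1(t)+D_2(t-T),
$$
where $D_1,D_2$ are independent of $T$, compactly supported and smooth in trace norm. So $\Gamma[D_1]$ and $\Gamma[D_2]$ are of trace class.

Let $\E$ be either $e^{-iTH}$ or the unitary operator $\E_T=e^{-iTH}(1-N)+N$. Since $f(H)N=N$, Lemma \ref{deep} gives $\|(1-P)U_2N\|_1\les\eps$. Replacing $e^{-iTH}$ by $\E$ in $B^\eps$ therefore costs $O(\eps)$. Commuting $P$ through $U_1$ and $U_2$ and applying Theorem \ref{adiab}, we find
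\be\label{dec}
\begin{aligned}
e_TU_2\,(1-P)\E P\,U_1={}&\Gamma_T+\Gamma[D_1]+e_T\Gamma[D_2]e_T^*\\
&-e_TU_2(1-P)\E[U_1,P]\\
&+e_T[P,U_2]\E U_1P+O(\eps).
\end{aligned}
\ee
The remainder is in trace norm, with a constant independent of $T$ and $\eps$. The left side has the same nonzero singular values as $(1-P)\E P$.

\emph{The upper bound.} Take $\eps=1$ and $\E=e^{-iTH}$. The left side of \eqref{dec} stays within a bounded distance of $\Gamma_T$ in trace norm. By Lemma \ref{det}, \eqref{norm} and \eqref{model},
\be\label{upper}
\D(B_T)\les(1-\|B_T\|)\,T^{-2\gamma}.
\ee
This is the first claim of the theorem.

Suppose $N=0$ and ii) fails. For a unit vector $\psi\in\Ran P\cap\ker Q$, \eqref{asym} gives $\|B_T\psi\|\to1$. For a unit vector $\phi\in\ker P\cap\Ran Q$, it gives $\|B_T^*\phi\|\to1$. In either case \eqref{upper} proves the last claim. From now on we assume ii).

\emph{The lower bound.} We first note the following.
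\begin{quote}
$(*)$ If $\psi_n\in\Ran P$ is bounded and $T_n\to\infty$, every weak limit point of $e^{-iT_nH}\psi_n$ lies in $\Ran Q$.
\end{quote}
Indeed, if $Q\xi=0$, then $|\langle\xi,e^{-iT_nH}\psi_n\rangle|\les\|Pe^{iT_nH}\xi\|\to0$ by \eqref{asym}.

We claim that
\be\label{gap}
\limsup_{T\to\infty}\|B_T\|<1 .
\ee
If not, there are $T_n\to\infty$ and unit vectors $\psi_n\in\Ran P$ such that $\phi_n=e^{-iT_nH}\psi_n$ satisfies $\|P\phi_n\|\to0$. Pass to weak limits $\psi$ and $\phi$. By $(*)$, $\phi\in\ker P\cap\Ran Q$, so $\phi=0$.

If $\xi$ is an eigenvector of $H$, then $|\langle\xi,\psi_n\rangle|=|\langle\xi,\phi_n\rangle|\to0$. If $\xi\in\Ran(Q-N)$, then $\|(1-P)e^{-iT_nH}\xi\|\to0$ by \eqref{asym}, so
$$
\langle\xi,\psi_n\rangle=\langle e^{-iT_nH}\xi,\phi_n\rangle\to0 .
$$
Hence $\psi\in\Ran P\cap\ker Q$, and $\psi=0$.

Now fix $\eps$, apply \eqref{dec} with $\E=e^{-iT_nH}$ to $U_1^*\psi_n$, and take the scalar product with $e_{T_n}U_2\phi_n$. The left side gives $\|(1-P)\phi_n\|^2\to1$. In each of the four middle terms on the right, a fixed compact operator acts on $U_1^*\psi_n$ or, by duality, on $U_2\phi_n$. These terms therefore tend to zero. We get $1\le c_*+C\eps$, which is false for small $\eps$. This proves \eqref{gap}.

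By \eqref{gap}, we can apply Lemma \ref{det} with $\Lambda$ the left side of \eqref{dec} and $\Lambda'=\Gamma_T$, again for $\eps=1$. It gives $\D(B_T)\gtrsim T^{-2\gamma}$ for large $T$.

\emph{Removing the eigenvalues.} Let $B'_T=(1-P)\E_TP$. We show that
\be\label{noeig}
\limsup_{T\to\infty}\|B_T'\|<1,\qquad \D(B'_T)/\D(B_T)\to1 .
\ee
Let $\Omega_T=Pe^{-iTH}P$ on $\Ran P$. By \eqref{comm}, $Pe^{itH_0}e^{-itH}P$ is a Fredholm family on $\Ran P$. It is norm continuous in $t$, so $\Omega_T$ has index zero. As $\Omega_T^*\Omega_T=1-B_T^*B_T$, \eqref{gap} shows that $\Omega_T^{-1}$ exists and is bounded uniformly for large $T$.

Let $\xi\in\Ran N$, and let $\phi$ be a weak limit point of $e^{-iTH}\Omega_T^{-1}P\xi$. Then $P\phi=P\xi$, and $\phi\in\Ran Q$ by $(*)$. By ii), $\phi=\xi$. Therefore
$$
N\Omega_T^{-1}PN=e^{iTH}N+o(1).
$$
Now $P\E_TP=C_T\Omega_T$, where $C_T=1+P(1-e^{-iTH})N\Omega_T^{-1}$. We have
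\begin{align*}
\det C_T&=\det\nolimits_{\Ran N}\big(1+N\Omega_T^{-1}PN(1-e^{-iTH})\big)\\
&=\det\nolimits_{\Ran N}e^{iTH}+o(1).
\end{align*}
So $|\det C_T|\to1$. Since $C_T-1$ has bounded rank and norm, $C_T^{-1}$ is bounded too. Finally $1-B_T'^*B'_T=\Omega_T^*C_T^*C_T\Omega_T$ on $\Ran P$, and \eqref{noeig} follows.

\emph{The limit.} We separate the two ends of the time interval, in the manner of Basor's localization theorem for Toeplitz determinants \cite{bas}. Fix $\eps$ and take $\E=\E_T$ in \eqref{dec}.

By Duhamel's formula, $\|(U_j-1)e^{-iTH_0}g\|$ is bounded by the integral of $\|Ve^{-i(T+t)H_0}g\|$ over $|t|\le1/\eps$, which tends to zero as $T\to\pm\infty$. Hence, as $T\to\infty$, we have the strong limits
\begin{align*}
e_TU_2(1-P)e^{-iTH}(1-N)&\to(1-P)W_+^*,\\
\big(e^{-iTH}(1-N)U_1Pe_T\big)^*&\to PW_-^* .
\end{align*}
In \eqref{dec} these operators multiply fixed trace class operators, so the products converge in trace norm. The summand $N$ of $\E_T$ gives terms of the form $e_TK$ with $K$ fixed. So there are trace class operators $K_{ab}$, independent of $T$, such that the left side of \eqref{dec} is within $C\eps+o(1)$, in trace norm, of
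$$
\Lambda_T=\Gamma_T+\sum_{a,b\in\{0,1\}}e_T^a\,K_{ab}\,e_T^{-b}.
$$

Let $e_T$ act diagonally on $\HH^2$, and put $J_T(g_0,g_1)=g_0+e_Tg_1$ for $g_0,g_1\in\HH^2$. Then $\widehat\Lambda_T=\widehat\Gamma_T+J_TKJ_T^*$ for a fixed trace class $K$, and
$$
\frac{\D(\Lambda_T)}{\D(\Gamma_T)}=\det\big(1+KJ_T^*\,\Xi_T\,J_T\big),\qquad\Xi_T=(1+\widehat\Gamma_T)^{-1}.
$$
The functions $\rho_T(t)$ and $\rho_T(t+T)$ converge pointwise. So $\widehat\Gamma_T$ and $e_T^*\widehat\Gamma_Te_T$ converge strongly, and by \eqref{norm} so do $\Xi_T$ and $e_T^*\Xi_Te_T$. Since $e_T\to0$ weakly and $\Xi_T$ is self-adjoint, $\Xi_Te_T$ and $e_T^*\Xi_T$ tend weakly to zero. Thus $J_T^*\Xi_TJ_T$ is bounded and converges weakly.

Write $K=K'K''$ with Hilbert--Schmidt factors. Then $K''J_T^*\Xi_TJ_TK'$ converges in trace norm, so the determinant above converges. By \eqref{model}, $T^{2\gamma}\D(\Lambda_T)$ has a finite limit.

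By Lemma \ref{det} and \eqref{noeig}, for small $\eps$,
$$
\limsup_{T\to\infty}\big|\D(\Lambda_T)/\D(B_T)-1\big|\le C\eps,
$$
with $C$ independent of $\eps$. The upper and lower limits of $T^{2\gamma}\D(B_T)$ are finite and positive, and their ratio is therefore $1+O(\eps)$. They do not depend on $\eps$, so they coincide. Theorem \ref{main} is proved.

\subsection{Checking the hypotheses}\label{hyp}
It remains to justify Remark 1. We first show that $Q$ depends on $V\in X$ in a locally Lipschitz way; compare \cite{py}. Let $H'=H+V'$, with Fermi projection $Q'$. Since $\mu$ is not an eigenvalue, we have the weakly convergent integral
$$
(1-Q')Q=\int_0^\infty(1-Q')e^{-\sigma|H'-\mu|}\,V'\,e^{-\sigma|H-\mu|}Q\dd\sigma .
$$
Moreover,
$$
\int_0^\infty\|we^{-\sigma|H-\mu|}\psi\|^2\dd\sigma\les\|\psi\|^2,
$$
locally uniformly in $V$. For energies away from $\mu$ this is clear. Near $\mu$ it follows from \eqref{stat} and the $L^2$ boundedness of the Laplace transform. So $\|(1-Q')Q\|\les\|V'\|_X$. Exchanging $H$ and $H'$ gives $\|Q-Q'\|\les\|V'\|_X$.

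In particular, for small $V$ we have $\|P-Q\|<1$ and $\|S(V)-1\|<2$, so i) and ii) hold.

Now let $V$ have one sign, and suppose that $-1$ is not an eigenvalue of $S(\lambda V)$ for any $\lambda\in[0,1]$. Let $Q_\lambda$ be the Fermi projection of $H_0+\lambda V$. By \cite{py}, the essential spectrum of $P-Q_\lambda$ is $[-a,a]$ with $a=\frac12\|S(\lambda V)-1\|$, and here $a<1$. So $(P,Q_\lambda)$ is a norm continuous family of Fredholm pairs \cite{ass}, and its index
$$
\dim(\Ran P\cap\ker Q_\lambda)-\dim(\ker P\cap\Ran Q_\lambda)
$$
keeps its initial value $0$. If $V\ge0$, a unit vector $\psi\in\ker P\cap\Ran Q$ would satisfy
$$
\mu\le\langle\psi,H_0\psi\rangle\le\langle\psi,H\psi\rangle<\mu,
$$
which is impossible. If $V\le0$, the same argument excludes $\Ran P\cap\ker Q$. As the index is zero, both intersections are trivial, and ii) holds.

\end{document}
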